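# On the analogy between real algebraic groups and their motion groups: Kirillov's orbits and the Mackey–Higson bijection

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Mackey–Higson bijection matches the tempered dual of a real reductive group with the unitary dual of its Cartan motion group. We extend it to every real linear algebraic group $G$. The irreducible tempered representations of $G$ are classified by Mackey parameters of the motion group $G_0$ that we call hyperbolic. The whole unitary dual of $G_0$ splits canonically into pieces whose K-theory has a basis of Bott classes, one for each irreducible tempered representation of $G$. For reductive groups this is the Mackey–Higson bijection, and for unipotent groups it is Kirillov's correspondence.

## 1. Introduction

### 1.1. Mackey's analogy beyond reductive groups

Let $G$ be a Lie group with finitely many components and $K$ a maximal compact subgroup. The *motion group* of $G$ is its contraction $G_0=K\ltimes(\mathfrak g/\mathfrak k)$.

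For reductive $G$, Mackey [19] proposed that most representations of $G$ and $G_0$ should have the same parameters. Higson [14] found a bijection between the unitary dual $\widehat{G_0}$ and the tempered dual $\widehat G^{\rm temp}$ for complex groups. Afgoustidis [1] did so for the real points of any connected reductive algebraic group. The topological, $C^*$-algebraic and algebraic properties of this bijection have since been studied closely [3, 4, 9, 13].

These works all assume $G$ reductive, with good reason. The motion group of the Heisenberg group is $\mathbb R^3$, whereas its dual is the union of a plane and a punctured line. In place of a bijection one has Kirillov's surjection $\widehat{G_0}=\mathfrak g^*\to\widehat G$, whose fibres are even-dimensional Euclidean spaces [16].

### 1.2. Connection with the Connes–Kasparov isomorphism; Duflo's work

Higson was guided by the Connes–Kasparov isomorphism, which says that $\widehat G^{\rm temp}$ and $\widehat{G_0}$ have the same K-theory [5]. That isomorphism holds without any reductivity assumption, by Chabert, Echterhoff and Nest [8]. One can therefore ask for a statement about individual representations that contains both the Mackey–Higson and the Kirillov correspondences.

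On the side of $G$, the tool is Duflo's reduction of the unitary dual of an algebraic group to those of double covers of reductive groups [11]. It makes no reference to $K$ or $G_0$. The task is to recognize its parameters inside $\widehat{G_0}$, and to account for the rest of $\widehat{G_0}$.

### 1.3. Contents of this paper

Recall that $\widehat{G_0}$ is parametrized by pairs $(\chi,\mu)$, with $\chi\in\mathfrak k^\perp\subset\mathfrak g^*$ and $\mu$ an irreducible representation of the stabilizer $K_\chi$. In §2 we single out the *hyperbolic* pairs. Theorem 3.4 says that their classes under $G$ parametrize $\widehat G^{\rm temp}$.

The main result is Theorem 4.1. It partitions all of $\widehat{G_0}$ according to the hyperbolic coadjoint orbits of $G$. Each hyperbolic pair $(\chi,\mu)$ determines a Bott class in the K-theory of its piece, built from a symplectic vector space $W_\chi$. These classes form a basis, in canonical bijection with $\widehat G^{\rm temp}$. For reductive groups $W_\chi=0$, and the Bott classes are just the points of $\widehat{G_0}$.

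In §5 we show that the Fock space of $W_\chi$ governs the $K$-types of the corresponding representation of $G$, and that this representation contracts onto its partner. We also determine the groups for which the correspondence is a bijection between the two duals.

Theorem 3.4 rests on the classification theorems of Harish-Chandra, Vogan and Duflo, and its reductive ingredient is the construction of [1]. The new geometric input is in §4. Its key point is that the elements of a reductive Lie algebra with imaginary spectrum and prescribed compact component form an equivariantly acyclic set. We do not identify our bijection of bases with a map induced by the Connes–Kasparov deformation.

## 2. Representations of the motion group

### 2.1. Notation

Throughout, $G$ is *almost algebraic*: a finite cover of an open subgroup of the real points of a linear algebraic group, possibly disconnected. It has a Levi decomposition $G=L\ltimes N$, with $N$ the unipotent radical, and is called reductive if $N=1$. Levi factors are conjugate under $N$, and every reductive or compact subgroup lies in one of them.

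Stabilizers are denoted by subscripts, and induction is unitary. *Tempered* means weakly contained in the regular representation. If $U$ is unipotent and $u\in\mathfrak u^*$, then $T_u$ is the Kirillov representation of $U$.

For a reductive group $R$ with maximal compact subgroup $K_R$, write $\mathfrak r=\mathfrak k_R\oplus\mathfrak p$. We realize $\mathfrak r$ algebraically by matrices, with $\mathfrak k_R$ skew and $\mathfrak p$ symmetric [20], and identify $\mathfrak r^*$ with $\mathfrak r$ by the trace form. The hyperbolic part $\xi_h$ in the Jordan decomposition of $\xi\in\mathfrak r^*$ does not depend on this realization. For $\lambda\in\mathfrak p$, let $P_\lambda=R_\lambda N_\lambda$, where $\mathfrak n_\lambda$ is the sum of the positive eigenspaces of $\operatorname{ad}\lambda$.

### 2.2. Mackey parameters

A *Mackey parameter* is a pair $(\chi,\mu)$ with $\chi\in\mathfrak k^\perp$ and $\mu\in\widehat{K_\chi}$. By [18], the representations
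$$\mathbf M_0(\chi,\mu)=\operatorname{Ind}_{K_\chi\ltimes\mathfrak g/\mathfrak k}^{G_0}(\mu\otimes e^{i\chi})$$
identify $\widehat{G_0}$ with the set of $K$-conjugacy classes of Mackey parameters.

### 2.3. Hyperbolic parameters

The following construction is Duflo's [11, Chapter I]. Given $f\in\mathfrak g^*$, put $B_0=G$. Let $U_i$ be the unipotent radical of $B_i$, and set
$$B_{i+1}=(B_i)_{f|\mathfrak u_i}\,U_i.$$
The sequence stops at a group $B$, with unipotent radical $U\supset N$. With $u=f|\mathfrak u$, we call $(B,u)$ the *Duflo pair* of $f$.

We have $B=B_uU$, so $B=R\ltimes U$ for any Levi factor $R$ of $B_u$. Let $\mathcal Y$ be the set of forms whose pair is conjugate to $(B,u)$, and put
$$\mathcal A=\{\varphi\in\mathfrak g^*:\varphi|\mathfrak u\in U\cdot u\}.$$
The next lemma is essentially in [11].

**Lemma 2.1.**

(a) *$\mathcal Y$ is a locally closed submanifold of $\mathfrak g^*$, and $G\times_B\mathcal A\to\mathcal Y$ is a diffeomorphism.*

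(b) *There is a $U$-invariant map $\ell:\mathcal A\to\mathfrak r^*$ with $\ell(\varphi)=\varphi|\mathfrak r$ whenever $\varphi|\mathfrak u=u$. It is an $R$-equivariant surjective submersion whose fibres are the $U$-orbits.*

*Proof.* We use induction on the dimension and number of components of $G$. Put $n=u|\mathfrak n$, so that $B_1=G_nN$.

Part (a) is clear if $B_1=G$. Otherwise, since $G\cdot n$ is locally closed, the forms lying over it make up the submanifold $G\times_{B_1}\{f:f|\mathfrak n\in N\cdot n\}$. When $f|\mathfrak n\in N\cdot n$, the pair of $f$ is that of $f|\mathfrak b_1$ for $B_1$. Two such pairs can be conjugate only under $B_1$. So (a) follows by induction.

Since $u([\mathfrak u_u,\mathfrak b])=0$, the group $U_u$ fixes $\varphi|\mathfrak b$ whenever $\varphi|\mathfrak u=u$. Hence $\ell$ is well defined, and it is an equivariant surjective submersion.

It remains to see that two forms which extend $u$ and agree on $\mathfrak b$ are $U$-conjugate. By induction we may assume that they agree on $\mathfrak b_1$. For any $f$ extending $n$, the annihilator of $\mathfrak n_n\cdot f$ is $\{Z:Z\cdot n\in\mathfrak n\cdot n\}=\mathfrak b_1$. Thus $N_n$ acts on the affine space $f+\mathfrak b_1^\perp$ with open orbits, hence transitively. ∎

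The $G$-orbits in $\mathcal Y$ therefore correspond to the $R$-orbits in $\mathfrak r^*$. For $\varphi\in\mathcal A$, the group $G_\varphi$ is an extension of $R_{\ell(\varphi)}$ by the unipotent group $U_\varphi$, and
$$\dim G\cdot\varphi=2\dim G/B+\dim U\cdot u+\dim R\cdot\ell(\varphi).\tag{2.1}$$

Call a coadjoint orbit *hyperbolic* if the corresponding $R$-orbit is hyperbolic. If $G\cdot f$ corresponds to $R\cdot\xi$, the *hyperbolic part* of $f$ is the $G$-orbit corresponding to $R\cdot\xi_h$. These notions do not depend on $R$, because Levi factors of $B_u$ are $U_u$-conjugate.

A Mackey parameter $(\chi,\mu)$ is *hyperbolic* if $G\cdot\chi$ is hyperbolic and $K_\chi$ is a maximal compact subgroup of $G_\chi$. Two of them are *$G$-equivalent* if the triples $(\chi,K_\chi,\mu)$ are conjugate under $G$.

**Lemma 2.2.** *The $G$-classes of hyperbolic parameters with $\chi\in\mathcal Y$ correspond bijectively to the $K_R$-classes of pairs $(\lambda,\mu)$, with $\lambda\in\mathfrak p$ and $\mu$ an irreducible representation of $(K_R)_\lambda$.*

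*Proof.* Consider all triples $(\chi,C,\mu)$ with $\chi\in\mathcal Y$ hyperbolic, $C$ maximal compact in $G_\chi$, and $\mu\in\widehat C$. By Lemma 2.1, their $G$-classes correspond to the $R$-classes of such triples for $R$. By the Cartan decomposition, these are the $K_R$-classes in the statement.

To see that each class contains a Mackey parameter, conjugate so that $K_R\subset K$. Then $K\cap B=K_R$, so the form $\lambda\oplus u$ on $\mathfrak b$ vanishes on $\mathfrak b\cap\mathfrak k$. Extend it to an element of $\mathfrak k^\perp$ and average over $(K_R)_\lambda$. The resulting form $\chi$ has $K_\chi=(K_R)_\lambda$. ∎

## 3. The bijection for tempered representations

### 3.1. Real infinitesimal character and Vogan's theorem for coverings

Even when $G$ is linear, we shall meet nonlinear and disconnected reductive groups. Their tempered dual was described in other terms by Ducloux [12]. We need the description of [1], and deduce it here from known theorems.

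In this subsection $R$ is reductive and $K$ stands for $K_R$. A representation is *tempiric* if it is irreducible and tempered, and the summands of its restriction to $R^0$ have real infinitesimal character.

**Lemma 3.1.** *For $\lambda\in\mathfrak p$ and $\eta$ a tempiric representation of $R_\lambda$, the representation $I(\lambda,\eta)=\operatorname{Ind}_{P_\lambda}^R(\eta\otimes e^{i\lambda})$ is irreducible and tempered. Every element of $\widehat R^{\rm temp}$ arises from exactly one $K$-class of pairs $(\lambda,\eta)$.*

*Proof.* First let $R$ be connected. For groups in Harish-Chandra's class, consider the representations $\operatorname{Ind}_{MAN}(\delta\otimes e^{i\lambda})$ with $\delta$ in the discrete series of $M$. We use three facts [26, Chapters 5, 13, 14]:

- Their summands exhaust the tempered dual.
- Two of them are equivalent if the data $(MA,\delta,\lambda)$ are $K$-conjugate, and disjoint otherwise.
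- The commutant of each is spanned by the normalized intertwining operators of the Weyl group elements fixing $\delta$ and $\lambda$.

Such a representation is $I(\lambda,J)$, where $J$ is the representation of $R_\lambda$ induced from $\delta\otimes1$. The summands of the various $J$ are exactly the tempiric representations of $R_\lambda$. Weyl group elements fixing $\lambda$ come from $R_\lambda$, and their operators are induced from $R_\lambda$. So $I(\lambda,\cdot)$ is fully faithful on finite sums of tempiric representations, and the lemma follows.

In general, the bijection between spaces of intertwiners just obtained for $R^0$ commutes with the action of $R_\lambda$. Taking invariants gives full faithfulness for the group $R^0R_\lambda$. Its other cosets in $R$ move $\lambda$ off $R^0\cdot\lambda$, so Mackey's criterion gives irreducibility and uniqueness for $R$. Exhaustion follows by inducing from $R^0$. ∎

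**Proposition 3.2.** *Each tempiric representation of $R$ has a single lowest $K$-type, of multiplicity one. Each $\mu\in\widehat K$ is the lowest $K$-type of exactly one tempiric representation $\mathbf V_R(\mu)$.*

*Proof.* Suppose first that $R$ is connected. The centre acts by scalars, so we may take $R$ semisimple.

We use Vogan's classification [24], which covers nonlinear connected groups. Identify $\mu$ with its highest weight on a Cartan subalgebra $\mathfrak t$ of $\mathfrak k$, and choose positive roots of $\mathfrak t$ in $\mathfrak r_{\mathbb C}$ making $\mu+2\rho_c$ dominant. Vogan attaches to $\mu$ a parabolic subgroup $MAN$ and a representation $\delta$ of $M$ with infinitesimal character
$$\gamma_\mu=\mu+2\rho_c-\rho+\tfrac12\textstyle\sum c_i\beta_i,$$
where the $\beta_i$ are distinct positive roots and $0\le c_i\le1$. The $K$-type $\mu$ occurs once in each $\operatorname{Ind}(\delta\otimes e^\nu)$. Every irreducible module with lowest $K$-type $\mu$ is a subquotient of one of these.

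*Step 1: at most one tempiric representation has $\mu$ as a lowest $K$-type.* We use a convexity estimate in the spirit of [22]. For $Y\in i\mathfrak k$, put
$$q(Y)=\tfrac14\big(\operatorname{tr}_{\mathfrak k}|\operatorname{ad}Y|-\operatorname{tr}_{\mathfrak p}|\operatorname{ad}Y|\big),\qquad a(Y)=q(Y)+\max\operatorname{Spec}\mu(Y).$$
For dominant $Y\in i\mathfrak t$,
$$a(Y)=\langle\mu+2\rho_c,Y\rangle-\tfrac12\textstyle\sum_{\alpha>0}|\alpha(Y)|\le\langle\gamma_\mu,Y\rangle.$$
Hence $a(Y)\le|\gamma_\mu||Y|$ for all $Y$.

Let $\pi$ be tempiric with lowest $K$-type $\mu$. It is a summand of some $\operatorname{Ind}_{M'A'N'}(\delta'\otimes1)$ with $\delta'$ discrete. So $\mu$ shares a $K\cap M'^0$-type with a discrete series of $M'^0$ contained in $\delta'$. Let $\gamma$ be the Harish-Chandra parameter of that discrete series.

The highest weight of the shared type is $\gamma+\rho_n'-\rho_c'$ plus a sum of roots positive on $\gamma$ [26, Chapter 6]. Moreover $\langle\rho_c'-\rho_n',\gamma\rangle=q(\gamma)$, because $\mathfrak n'\oplus\theta\mathfrak n'$ contributes equally to $\mathfrak k$ and $\mathfrak p$. Thus $a(\gamma)\ge|\gamma|^2$, and $|\gamma|\le|\gamma_\mu|$.

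On the other hand, $\pi$ is a subquotient of $\operatorname{Ind}(\delta\otimes e^\nu)$ with $\nu$ real, so $|\gamma|^2=|\gamma_\mu|^2+|\nu|^2$. Therefore $\nu=0$. This determines $\pi$, and $\mu$ occurs in it once.

*Step 2: each $K$-type is a finite integer combination of restrictions of tempiric representations.* The idea is Zuckerman's; compare [25, 7].

Take a $\theta$-stable Borel subalgebra with nilradical $\mathfrak v$. By Blattner's formula [17, Chapter V], the Euler characteristic of cohomological induction from a character has $K$-character $\pm\sum_\beta\operatorname{ch}(\gamma+\beta)$. Here $\operatorname{ch}$ is Weyl's character, $\beta$ runs through the weights of $S(\mathfrak v\cap\mathfrak p_{\mathbb C})$, and $\gamma$ can be any integral weight.

An alternating sum over the weights of $\Lambda(\mathfrak v\cap\mathfrak p_{\mathbb C})$ now expresses $\mu$ through modules of finite length. By the Langlands classification these are combinations of standard modules. By Lemma 3.1, a standard module has the $K$-character of a finite sum of tempiric representations.

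*Step 3: counting.* Let $\mathcal K$ be the finite set of $K$-types of norm at most $r$. Let $\mathcal T$ be the set of tempiric representations containing one of them. By Step 1, the sets of lowest $K$-types of the members of $\mathcal T$ are disjoint nonempty subsets of $\mathcal K$. By Step 2, the multiplicity map $\mathbb Z^{\mathcal K}\to\mathbb Z^{\mathcal T}$ is injective. So these subsets are singletons and cover $\mathcal K$.

*Step 4: disconnected groups.* For a finite sum $\eta$ of tempiric representations, let $\eta^{\rm low}$ be the sum of the lowest $K^0$-types of its irreducible $R^0$-summands. It is a $K$-module. By the connected case, restriction
$$\operatorname{Hom}_{R^0}(\eta_1,\eta_2)\to\operatorname{Hom}_{K^0}(\eta_1^{\rm low},\eta_2^{\rm low})$$
is bijective. Taking $K$-invariants shows that $\eta\mapsto\eta^{\rm low}$ is fully faithful. It commutes with induction from the identity components, so it reaches every $K$-type. ∎

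### 3.2. Construction of the bijection

Return to $G$ and fix a Duflo pair, with $B=R\ltimes U$. We first recall how to extend $T_u$.

Let $\mathfrak j$ be the largest ideal of $\mathfrak u$ contained in $\ker u$. If $\mathfrak u/\mathfrak j$ has nilpotency class at least three, the penultimate nonzero term of its lower central series is a noncentral abelian ideal. The stabilizer $U'\ne U$ of the restriction of $u$ to that ideal is $R$-stable, and $T_u=\operatorname{Ind}_{U'}^UT_{u|\mathfrak u'}$.

Iterating gives a canonical subgroup $U^\flat$ whose Kirillov representation factors through a Heisenberg group, with symplectic space $W^\flat$ (possibly zero). Let $\widetilde R$ be the metaplectic double cover of $R$ defined by $W^\flat$, and $\omega$ the oscillator representation of $\widetilde R\ltimes U^\flat$. Then
$$\omega_u=\operatorname{Ind}_{\widetilde R\ltimes U^\flat}^{\widetilde R\ltimes U}\omega$$
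extends $T_u$.

A symplectic representation of a compact group has invariant positive complex structures, and they form a connected set. We fix the sign convention so that
$$\omega|_{\widetilde K_R}=\varepsilon\otimes S(W^\flat),$$
where $\varepsilon$ is the character on the vacuum. This character is *genuine*: it is nontrivial on the kernel of the cover.

Given a hyperbolic parameter $(\chi,\mu)$, let $(\lambda,\mu)$ correspond to it by Lemma 2.2. Put $\mathbf V=\mathbf V_{\widetilde R_\lambda}(\mu\otimes\varepsilon^{-1})$ and $Q=P_\lambda U^\flat$, and define
$$\mathbf M(\chi,\mu)=\operatorname{Ind}_B^G\big(I(\lambda,\mathbf V)\otimes\omega_u\big)=\operatorname{Ind}_Q^G\big(\mathbf V\otimes e^{i\lambda}\otimes\omega\big).\tag{3.1}$$
All choices of $(B,u,R,K_R)$ for a given $\mathcal Y$ are conjugate, so the class of (3.1) does not depend on them.

**Lemma 3.3.** *Let $(B,u)$ run through the Duflo pairs up to conjugacy, and $\tau$ through the genuine irreducible unitary representations of $\widetilde R$. Then $\operatorname{Ind}_B^G(\tau\otimes\omega_u)$ runs through $\widehat G$ without repetition. It is tempered if and only if $\tau$ is.*

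*Proof.* The first assertion is Duflo's [11, Chapter III]. We recall the induction in order to follow temperedness, much as in [8].

The $G$-orbits in $\widehat N=\mathfrak n^*/N$ are locally closed. By [18], each $\pi\in\widehat G$ lies over one orbit $\Sigma=G\cdot T_n$. It is induced from a unique irreducible representation $\pi_1$ of $B_1=G_nN=L_1\ltimes N$ which is a multiple of $T_n$ on $N$. Every such $\pi_1$ induces irreducibly.

Let $\mathbb K$ denote the compact operators on the space of $T_n$. The subquotient of $C^*(N)$ over $\Sigma$ is $\operatorname{Ind}_{L_1}^L\mathbb K$. We have $C_r^*(G)=C^*(N)\rtimes_rL$, and Lie groups with finitely many components are exact [15]. Hence $\pi$ is tempered exactly when it comes from $(\operatorname{Ind}_{L_1}^L\mathbb K)\rtimes_rL$. Likewise $\pi_1$ is tempered exactly when it comes from $\mathbb K\rtimes_rL_1$. Induction is a Morita equivalence between these reduced crossed products [21]. So $\pi$ is tempered if and only if $\pi_1$ is.

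If $B_1=G$, then $\pi=\tau\otimes\omega_u$ for a unique genuine $\tau$. The extension $\omega_u$ identifies $\mathbb K\rtimes_rR$ with $\mathbb K$ tensored with the genuine summand of $C_r^*(\widetilde R)$. This proves the lemma in that case.

Otherwise, apply the induction hypothesis to $B_1$. The restriction of $T_u$ to $N$ is carried by the $U$-orbit of $T_{u|\mathfrak n}$. So the pairs of $B_1$ that give multiples of $T_n$ are those with $u|\mathfrak n\in N\cdot n$. As in Lemma 2.1, their $B_1$-classes are the $G$-classes of pairs of $G$ lying over $G\cdot n$. ∎

**Theorem 3.4.** *Let $G$ be almost algebraic.*

(a) *For every hyperbolic Mackey parameter, $\mathbf M(\chi,\mu)$ is irreducible and tempered.*

(b) *Two hyperbolic parameters give equivalent representations if and only if they are $G$-equivalent.*

(c) *Every irreducible tempered representation of $G$ is obtained in this way.*

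*Proof.* By Lemma 3.1 and Proposition 3.2, the genuine part of the tempered dual of $\widetilde R$ is parametrized by the classes of pairs $(\lambda,\mu')$ with $\mu'$ genuine. Tensoring with $\varepsilon$ turns these into the pairs of Lemma 2.2. Now apply Lemma 3.3. ∎

## 4. The whole dual of the motion group

### 4.1. Bott classes

For a hyperbolic orbit $\mathcal O$, let $X_{\mathcal O}$ be the set of $f\in\mathfrak k^\perp$ with hyperbolic part $\mathcal O$. These $K$-invariant sets partition $\mathfrak k^\perp$, and hence $\widehat{G_0}$. We shall see that they are locally closed. The corresponding subquotient of $C^*(G_0)$ is $C_0(X_{\mathcal O})\rtimes K$. Its K-theory is the compactly supported equivariant K-theory $\mathrm K_K^*(X_{\mathcal O})$.

Let $(\chi,\mu)$ be a hyperbolic parameter with $\chi\in\mathcal O$. In the symplectic space $T_\chi\mathcal O$, the subspace $\mathfrak k\cdot\chi$ is isotropic, with orthogonal $T_\chi\mathcal O\cap\mathfrak k^\perp$. So
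$$W_\chi=(T_\chi\mathcal O\cap\mathfrak k^\perp)/\mathfrak k\cdot\chi$$
is a symplectic $K_\chi$-module. Give it an invariant positive complex structure.

By the slice theorem, there is a smooth $K$-map $q$ from a neighbourhood of $K\cdot\chi$ in $\mathfrak k^\perp$ to $K\times_{K_\chi}W_\chi$ which sends $\chi$ to $[1,0]$ and whose derivative induces the identity on $W_\chi$. Pull back the Koszul complex $\mu\otimes\Lambda^\bullet W_\chi$ by $q$. We shall prove that, on $X_{\mathcal O}$ and near $K\cdot\chi$, the pullback is exact away from $K\cdot\chi$. It therefore defines a *Bott class*
$$\mathbf b(\chi,\mu)\in\mathrm K_K^0(X_{\mathcal O}).$$

**Theorem 4.1.** *Let $(\chi,\mu)$ be a hyperbolic parameter and $\mathcal O=G\cdot\chi$.*

(a) *$X_{\mathcal O}$ is locally closed. There is a proper surjective $K$-map $X_{\mathcal O}\to K\times_{K_\chi}W_\chi$ inducing an isomorphism in equivariant K-theory.*

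(b) *The $K$-classes of hyperbolic parameters that are $G$-equivalent to $(\chi,\mu)$ are parametrized by the vector space $W_\chi^{K_\chi}$.*

(c) *The class $\mathbf b(\chi,\mu)$ is well defined and depends only on the $G$-class of $(\chi,\mu)$. The assignment*
$$\mathbf M(\chi,\mu)\longmapsto\mathbf b(\chi,\mu)$$
*is a bijection from $\widehat G^{\rm temp}$ onto a $\mathbb Z$-basis of $\bigoplus_{\mathcal O}\mathrm K_K^0(X_{\mathcal O})$. The groups $\mathrm K_K^1(X_{\mathcal O})$ vanish.*

### 4.2. Coordinates

**Lemma 4.2.** *After conjugating $(B,u,R)$, we have $K_R\subset K$, and there are a real $K_R$-module $W$ and smooth $K_R$-maps $\kappa:W\to\mathfrak k_R$ and $f:W\times\mathfrak p\to\mathfrak k^\perp$ with the following properties.*

(i) *$f$ induces a diffeomorphism $K\times_{K_R}(W\times\mathfrak p)\to\mathcal Y\cap\mathfrak k^\perp$.*

(ii) *The orbit $G\cdot f(w,X)$ corresponds to $R\cdot(\kappa(w)+X)$.*

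(iii) *If a closed subgroup $C\subset K_R$ fixes $w$, the projection $\kappa_{\mathfrak c}$ of $\kappa$ to $\mathfrak c$ vanishes at $w$ together with its derivative.*

(iv) *$\dim W=2\dim\mathfrak g/(\mathfrak k+\mathfrak b)+\dim U\cdot u$.*

*Proof.* We start with a remark. Suppose $R$ acts on unipotent groups $U'\subset U''$. Join them by the products of $U'$ with the terms of the upper central series of $U''$, and choose $R$-stable complements between the successive Lie algebras. A product of exponentials then gives an equivariant map $\mathfrak u''/\mathfrak u'\to U''$ which induces a diffeomorphism onto $U''/U'$.

Next we construct a $K_R$-module $E$ and a smooth map $s:E\to G$, with $s(0)=1$ and $s(ke)=ks(e)k^{-1}$ for $k\in K_R$, such that
$$K\times E\times\mathfrak p\times U\to G,\qquad(k,e,X,x)\mapsto k\,s(e)\exp(X)\,x\tag{4.1}$$
is a diffeomorphism.

Choose $L\supset R$. By Borel–Tits [6], $L$ has a parabolic subgroup $L_PN_P$ with $U\cap L\subset N_P$ and $R\subset L_P$. By Mostow [20], some Cartan involution preserves $R\subset L_P\subset L$. After conjugation its fixed group is $K$. Mostow's decomposition gives
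$$L_P=(K\cap L_P)\exp(E')\exp(\mathfrak p),$$
where $E'$ is the orthogonal complement of $\mathfrak p$ in the symmetric part of $\mathfrak l_P$. The remark gives a section $\sigma:E''\to N_P$ for $N_P/(U\cap L)$. Since $L=K\times_{K\cap L_P}L_PN_P$, we can take $E=E'\oplus E''$ and $s(e',e'')=\exp(e')\sigma(e'')$.

By (4.1) and Lemma 2.1, the map $[k,e,\varphi]\mapsto ks(e)\cdot\varphi$ identifies $K\times_{K_R}(E\times\mathcal A)$ with $\mathcal Y$. The image lies in $\mathfrak k^\perp$ exactly when $\varphi$ vanishes on $\mathfrak k_e=\operatorname{Ad}(s(e))^{-1}\mathfrak k$.

Put $d_e=s(e)^{-1}ds_e$. Differentiating (4.1) gives
$$\mathfrak g=\mathfrak k_e\oplus d_e(E)\oplus\mathfrak p\oplus\mathfrak u.$$
So such a $\varphi$ is freely determined by $\eta=\varphi\circ d_e\in E^*$, by $\varphi|\mathfrak p$, and by $v=\varphi|\mathfrak u\in U\cdot u$. For $Z\in\mathfrak k_R$, equivariance of $s$ gives $d_e(Ze)=\operatorname{Ad}(s(e))^{-1}Z-Z$. Therefore $\varphi(Z)=-\eta(Ze)$.

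Let $u^0\in\mathfrak b^*$ extend $u$ by zero on $\mathfrak r$. The definition of $\ell$ gives
$$\ell(\varphi)=\varphi|\mathfrak r+m(v),\qquad m(x\cdot u)=-(x\cdot u^0)|\mathfrak r\quad(x\in U).$$
Identify $U\cdot u$ with $\mathfrak u/\mathfrak u_u$ by the remark. Set $W=E\oplus E^*\oplus\mathfrak u/\mathfrak u_u$, and replace the coordinate $\varphi|\mathfrak p$ by $X=\ell(\varphi)|\mathfrak p$. This proves (i), (ii) and (iv), with
$$\langle\kappa(e,\eta,v),Z\rangle=-\eta(Ze)+m(v)(Z).$$

For (iii), let $Z\in\mathfrak c$. The first term vanishes to second order wherever $Z$ kills $e$ and $\eta$. The derivative of the second along $Y\cdot v$, for $Y\in\mathfrak u$, is $v([Y,Z])$, which is zero when $C$ fixes $v$. The fixed set of $C$ in $U\cdot u$ is connected and $m(u)=0$, so the second term also vanishes there. ∎

### 4.3. Matrices with imaginary spectrum

For $R$ reductive and $\kappa\in\mathfrak k_R$, put
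$$D_R(\kappa)=\{X\in\mathfrak p:\ \kappa+X\text{ has purely imaginary spectrum}\}.$$
We study this set through an auxiliary map. For $\xi\in\mathfrak r$, filter the underlying vector space by the sums $V^{\ge a}$ of the generalized eigenspaces whose eigenvalues have real part at least $a$. Let $h(\xi)$ be the symmetric matrix with the same filtration.

Write $\xi_h=\operatorname{Ad}(kp)\lambda$ with $\lambda\in\mathfrak p$, $k\in K_R$ and $p\in P_\lambda$. Then $h(\xi)=\operatorname{Ad}(k)\lambda$. So $h:\mathfrak r\to\mathfrak p$ is a $K_R$-map, and
$$\xi_h\in R\cdot\lambda\iff h(\xi)\in K_R\cdot\lambda.\tag{4.2}$$

In any unitary basis where $\xi$ is upper triangular with decreasing real parts on the diagonal, $h(\xi)$ is the real part of that diagonal. Compactness of the unitary group then shows that $h$ is continuous. Comparison with $\operatorname{tr}\xi^2$ gives
$$|h(\kappa+X)|^2\ge|X|^2-|\kappa|^2.\tag{4.3}$$
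In particular $D_R(\kappa)$ is compact and lies in the ball of radius $|\kappa|$. It contains $0$.

Fix $\lambda\in\mathfrak p$ and put $C=(K_R)_\lambda$. We have $h(\xi)=\lambda$ exactly when $\xi=\lambda+m+n$, with $n\in\mathfrak n_\lambda$ and $m\in\mathfrak r_\lambda$ of imaginary spectrum. Taking skew parts maps $\mathfrak n_\lambda$ isomorphically onto the orthogonal complement of $\mathfrak c$ in $\mathfrak k_R$. Let $n(\kappa)\in\mathfrak n_\lambda$ have skew part $\kappa-\kappa_{\mathfrak c}$. Then
$$h(\kappa+X)=\lambda\iff\kappa+X=\lambda+\kappa_{\mathfrak c}+y+n(\kappa)\ \text{ for some }y\in D_{R_\lambda}(\kappa_{\mathfrak c}).\tag{4.4}$$

Call a compact $H$-space *acyclic* if its map to a point is an isomorphism in $\mathrm K_H^*$. We use the following Vietoris–Begle principle for compact Lie groups $H$. A proper $H$-map between locally closed invariant subsets of smooth $H$-manifolds is an isomorphism in $\mathrm K_H^*$ if each fibre is acyclic for the stabilizer of its base point. This follows by comparing Segal's spectral sequences [23, §5] over the orbit space of the target.

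**Lemma 4.3.** *$D_R(\kappa)$ is acyclic for every closed subgroup $H\subset K_R$ fixing $\kappa$.*

*Proof.* We use induction on $\dim R$. Put $\mathfrak p'=\mathfrak p\cap[\mathfrak r,\mathfrak r]$. The elements $h(\kappa+X)$ and $X$ have the same central component. So $\Phi(X)=h(\kappa+X)$ defines an $H$-map $\mathfrak p'\to\mathfrak p'$, with fibres given by (4.4), and $\Phi^{-1}(0)=D_R(\kappa)$.

By (4.3), the maps $X\mapsto h(t\kappa+X)$, for $0\le t\le1$, form a proper homotopy from the identity to $\Phi$. Thus $\Phi$ is an isomorphism in $\mathrm K_H^*$.

For $\lambda\ne0$ in $\mathfrak p'$ we have $\dim R_\lambda<\dim R$. The fibre over $\lambda$ is then $H_\lambda$-acyclic, by (4.4) and induction. Hence
$$\Phi:\mathfrak p'\setminus D_R(\kappa)\to\mathfrak p'\setminus\{0\}$$
is also an isomorphism in $\mathrm K_H^*$. The five lemma gives the same conclusion for $D_R(\kappa)\to\{0\}$. ∎

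### 4.4. Proof of Theorem 4.1

Let $\mathcal O$ correspond to $R\cdot\lambda$ with $\lambda\in\mathfrak p$. Put $C=(K_R)_\lambda$ and $n(w)=n(\kappa(w))$. For $w\in W$ and $y\in\mathfrak p\cap\mathfrak r_\lambda$, let $F(w,y)=f(w,X)$, where $X$ is defined by
$$\kappa(w)+X=\lambda+\kappa_{\mathfrak c}(w)+y+n(w).$$

*The K-theory.* By Lemma 4.2, (4.2) and (4.4), $X_{\mathcal O}$ is closed in $\mathcal Y\cap\mathfrak k^\perp$, and $F$ induces a homeomorphism
$$K\times_C\{(w,y):y\in D_{R_\lambda}(\kappa_{\mathfrak c}(w))\}\longrightarrow X_{\mathcal O}.$$
The projection $p:X_{\mathcal O}\to K\times_CW$ is proper by (4.3), and its fibres are acyclic by Lemma 4.3. So $p^*$ is an isomorphism. Its inverse is $\sigma^*$, where $\sigma[k,w]=kF(w,0)$ is a section of $p$.

*The hyperbolic parameters.* For $w\in W^C$ we have $\kappa_{\mathfrak c}(w)=0$. The fibre of $p$ over $[1,w]$ is then the single point $\chi_w=F(w,0)$, whose stabilizer in $K$ is $C$.

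Since $s(e)$ commutes with $C$ for $e\in E^C$, the triple $(\chi_w,C,\mu)$ corresponds to $(\lambda+n(w),C,\mu)$. Now $\lambda+n(w)=\operatorname{Ad}(x)\lambda$ for a unique $x\in N_\lambda$, and $x$ commutes with $C$ by uniqueness. Hence $(\chi_w,\mu)$ is hyperbolic and $G$-equivalent to $(\chi_0,\mu)$.

Conversely, let $(\chi',\mu')$ be hyperbolic with $\chi'\in\mathcal O$. Conjugate under $K$ so that $p(\chi')=[1,w]$. Then $K_{\chi'}\subset C_w$, and $K_{\chi'}$ is isomorphic to $C$. A compact Lie group is not isomorphic to a proper closed subgroup, so $w\in W^C$ and $\chi'=\chi_w$. Together with Lemma 2.2, this proves (b).

*The tangent space.* Fix $w\in W^C$. We claim that $d\sigma$ at $[1,w]$ is an isomorphism onto $T_{\chi_w}\mathcal O\cap\mathfrak k^\perp$.

By Lemma 4.2(iii), the derivative of $\lambda+\kappa_{\mathfrak c}(\cdot)+n(\cdot)$ at $w$ takes values in $\mathfrak n_\lambda$. This space is tangent to $R\cdot\lambda$ at $\xi=\lambda+n(w)$. As $\ell$ is a submersion, the image of $d\sigma$ is tangent to $\mathcal O$.

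Suppose $(Z,\dot w)\in\mathfrak k\oplus W$ maps to zero. By Lemma 4.2(i), we have $Z\in\mathfrak k_R$, $\dot w=-Zw$ and $[Z,\xi]\in\mathfrak n_\lambda$. Since $\operatorname{ad}\xi$ is invertible on $\mathfrak r/(\mathfrak r_\lambda+\mathfrak n_\lambda)$, we get $Z\in\mathfrak c$ and $\dot w=0$. So $d\sigma$ is injective.

Finally, (2.1) and Lemma 4.2(iv) give $\dim\mathcal O=2\dim K/C+\dim W$. Thus $T_{\chi_w}\mathcal O\cap\mathfrak k^\perp$ has dimension $\dim K/C+\dim W$, and the claim follows. In particular $d\sigma$ identifies $W$ with $W_{\chi_w}$, which completes (a).

*The Bott classes.* Choose $q$ at $\chi_w$ as in §4.1. By the claim, $q\circ\sigma$ is a diffeomorphism near the orbit of $[1,w]$. So the distance from $q(F(w',0))$ to the zero section is at least $c|w'-w|$, for some $c>0$ and all $w'$ near $w$.

On $X_{\mathcal O}$ we have
$$|y|\le|\kappa_{\mathfrak c}(w')|=O(|w'-w|^2).$$
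Hence, for $w'$ near $w$, the point $q(F(w',y))$ lies on the zero section only when $(w',y)=(w,0)$. So $\mathbf b(\chi_w,\mu)$ is defined.

Its image under $\sigma^*$ in $\mathrm K_C^0(W)$ is $\mu$ times the Thom class centred at $w$, for the complex structure coming from $W_{\chi_w}$. This does not depend on $q$. The symplectic form varies continuously with $w\in W^C$, so it depends neither on $w$ nor on the choice of positive complex structure.

By equivariant Bott periodicity [23, §3], these classes form a basis of $\mathrm K_C^0(W)$ as $\mu$ runs through $\widehat C$, and $\mathrm K_C^1(W)=0$. With Theorem 3.4, this proves (c). ∎

## 5. First properties of the correspondence

The space $W_\chi$ was found in the geometry of $\widehat{G_0}$. It also appears in the representation of $G$.

**Proposition 5.1.** *In the notation of (3.1),*
$$\mathbf M(\chi,\mu)|_K\simeq\operatorname{Ind}_{K_\chi}^K\big(\mathbf V\otimes\varepsilon\otimes S(W_\chi)\big).$$
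*In particular it contains $\mathbf M_0(\chi,\mu)|_K$.*

*Proof.* By §4.4 we may take $\chi=\chi_0$. Put $E^\flat=E\oplus\mathfrak u/\mathfrak u^\flat\simeq\mathfrak g/(\mathfrak k+\mathfrak q)$. By (4.1) and the compact picture of $I(\lambda,\mathbf V)$, the restriction is induced from the $C$-module $\mathbf V\otimes\omega\otimes L^2(E^\flat)$. Hermite functions identify $L^2(E^\flat)$ with $S(E^\flat_{\mathbb C})$. It remains to show that $W_\chi\simeq E^\flat_{\mathbb C}\oplus W^\flat$.

The form $\chi([\cdot,\cdot])$ on $\mathfrak q$ has nondegenerate quotient $W^\flat$. By (2.1), $\dim\mathcal O=2\dim G/Q+\dim W^\flat$, so $\mathfrak q$ is coisotropic. Using $\mathfrak q$ and the isotropic subspace $\mathfrak k\cdot\chi$ in turn, we get isomorphisms of complex $C$-modules
$$(\mathfrak g/\mathfrak q)_{\mathbb C}\oplus W^\flat\simeq T_\chi\mathcal O\simeq(\mathfrak k/\mathfrak c)_{\mathbb C}\oplus W_\chi.$$
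Cancelling $(\mathfrak k/\mathfrak c)_{\mathbb C}$ finishes the proof. ∎

Hyperbolic parameters are stable under $\chi\mapsto\chi/t$ for $t>0$. This rescaling realizes the correspondence as a contraction. For reductive groups, see Dooley–Rice [10] and the finer results of [2].

**Proposition 5.2.** *Let $\pi_t=\mathbf M(\chi/t,\mu)$ and $\pi_0=\mathbf M_0(\chi,\mu)$. There are $K$-equivariant isometries $J_t$ from the space of $\pi_0$ into that of $\pi_t$ such that, for all $X\in\mathfrak g$,*
$$\pi_t(\exp tX)J_t-J_t\pi_0(X+\mathfrak k)\to0\quad\text{strongly as }t\to0.$$

*Proof.* Choose the data so that $\chi|\mathfrak b=\lambda\oplus u$ and $C=K_\chi\subset R$. Then $K\cap Q=C$.

The inducing representations $\sigma_t$ of $Q$ act on a fixed space. The parameter $t$ divides $\lambda$ and the central character of the Heisenberg group by $t$, and divides the operators from $W^\flat$ by $\sqrt t$. Let $H_\mu$ be the lowest type of $\mathbf V$ tensored with the vacuum. For $a\in H_\mu$ and $Z\in\mathfrak q$,
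$$t\,d\sigma_t(Z)a=i\chi(Z)a+O(\sqrt t).$$

Choose a $C$-stable complement $\mathfrak e$ of $\mathfrak k+\mathfrak q$, of dimension $d$, and an invariant $\beta\in C_c^\infty(\mathfrak e)$ of $L^2$-norm one. In the tubular coordinates $k\exp(e)$ on $G/Q$, define for small $t$ the half-density
$$(J_t\psi)(k,e)=t^{-d/4}\beta(e/\sqrt t)\exp(-i\chi(e)/t)\,\psi(k),\qquad\psi\in C^\infty(K,H_\mu)^C.$$

Write $\operatorname{Ad}(k^{-1})X=X_{\mathfrak k}+X_{\mathfrak e}+X_{\mathfrak q}$. On the support of $J_t\psi$ we have $e=O(\sqrt t)$. Up to errors of that order, the three components contribute $0$, $i\chi(X_{\mathfrak e})$ and $i\chi(X_{\mathfrak q})$ to $t\,d\pi_t(X)$. As $\chi$ vanishes on $\mathfrak k$,
$$t\,d\pi_t(X)J_t\psi=J_t\,d\pi_0(X+\mathfrak k)\psi+O(\sqrt t),$$
uniformly for $\psi$ in $C^1$-bounded sets. Duhamel's formula and density give the result. ∎

We can also say exactly when no Bott factor is needed.

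**Corollary 5.3.** *The rule $\mathbf M_0(\chi,\mu)\mapsto\mathbf M(\chi,\mu)$ is a bijection from all of $\widehat{G_0}$ onto $\widehat G^{\rm temp}$ if and only if $N$ is abelian and $G$ acts on $\mathfrak n$ through a compact group.*

*Proof.* By §4.4, the rule is everywhere defined and injective exactly when $W=0$ for every Duflo pair. This means that $G/B$ is compact and $U$ fixes $u$.

If this always holds, every form vanishes on $[\mathfrak n,\mathfrak n]$, so $N$ is abelian. Then $B\subset G_n$, so all $G$-orbits in $\mathfrak n^*$ are compact and the image of $G$ is bounded.

Conversely, under the stated conditions each $G_n$ is cocompact and has unipotent radical $N$. The Duflo pairs are then the $(G_n,n)$, and $W=0$. ∎

**Remark 5.4.** For reductive $G$, formula (3.1) is the construction of [1]. For unipotent $G$, every parameter is hyperbolic, $X_{\mathcal O}=\mathcal O$, and $\mathbf M$ is Kirillov's map.

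The Poincaré group $\mathrm{SL}(2,\mathbb C)\ltimes\mathbb R^{1,3}$ mixes the two behaviours:

| Momentum | $R$ | $W_\chi$ |
|---|---|---|
| zero | $\mathrm{SL}(2,\mathbb C)$ | $0$ |
| timelike | $\mathrm{SU}(2)$ | $\mathbb C^3$ |
| lightlike | $\mathrm U(1)$ or $\{\pm1\}$ | $\mathbb C$ |
| spacelike | $\mathrm{SU}(1,1)$ | $\mathbb C$ |

For a massive particle $\mu$ is the spin, and for $R=\mathrm U(1)$ it is the helicity.

**Remark 5.5.** The continuity proved in [3] for reductive groups does not extend. Take $G=\mathrm{SL}(2,\mathbb R)\ltimes\mathbb R^2$ and $v\ne0$. The forms $(0,v/j)$ all give the same representation of $G$. Its restriction to $\mathrm{SL}(2,\mathbb R)$ is $L^2(\mathbb R^2)$, which weakly contains no discrete series. The corresponding representations of $G_0$ converge to every $\mathbf M_0(0,\mu)$ as $j\to\infty$.
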